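\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\eps{\varepsilon}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\fS{\mathfrak S}
\def\fh{\mathfrak h}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cN{\mathcal N}
\def\cT{\mathcal T}
\def\sX{\mathsf X}
\def\d{\,{\rm d}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gram}{Gram}

\title{Counting symmetric integer matrices with a given determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

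\begin{abstract}
For all sufficiently large $n$, we count the symmetric $n\times n$ integer matrices with determinant $h\neq0$ and entries in $[-N,N]$, with error term $O(N^{n(n-1)/2-1+\eps})$. This exponent is best possible, and the estimate is uniform in $h$. For smooth weights and every $n\geq6$, we save a factor $N^{(n-5)/4-\eps}$. Our method splits a quadratic form into two blocks, which can be varied independently once a discriminant group is fixed, and uses orthogonality over that group in place of a spectral gap.
\end{abstract}

\maketitle

\section{Introduction}

An old problem in the arithmetic of quadratic forms is to describe how the integral forms of a given determinant are distributed. In matrix language, one studies the integer points of
\[ V_h=\{S\in\Sym_n:\det S=h\}, \]
where $\Sym_n$ is the space of symmetric $n\times n$ matrices and $h$ is a non-zero integer. For $n\geq3$, this is one of the main examples of an affine symmetric variety. Duke--Rudnick--Sarnak \cite{DRS} and Eskin--McMullen \cite{EM} showed that, for fixed $h$, the number of its integer points of norm at most $N$ is asymptotic to a constant multiple of $N^D$, where
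\[ D=n(n-1)/2. \]
Borovoi--Rudnick \cite{BR} expressed the constant in terms of local densities.

This paper concerns the size of the error term for
\[ \cN(h,N)=|\{S\in V_h(\Z): |S_{ij}|\leq N \text{ for all } i,j\}|, \]
and its dependence on $h$. As $\cN(h,N)$ changes only at integer values of $N$, one cannot hope for an error smaller than $N^{D-1}$. We show that this barrier is attained when $n$ is large.

To describe the main term, let $\omega_v$ be the measure on $V_h(\Q_v)$ attached to the form $\d S/\d(\det S)$ at a place $v$, and let $\fh_v(S)=\pm1$ be the Hasse invariant. We define
\[ \fS_h^+=\prod_p\int_{V_h(\Z_p)}\d\omega_p,\qquad \fS_h^-=\prod_p\int_{V_h(\Z_p)}\fh_p\d\omega_p,\qquad \d\nu_h=(\fS_h^++\fh_\infty\fS_h^-)\d\omega_\infty. \]
By a \emph{box} we mean a set of the shape $\{S\in\Sym_n(\R):S_{ij}\in I_{ij}\text{ for } i\leq j\}$, whose \emph{sides} $I_{ij}$ are intervals. The following is our main result.

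\begin{theorem}\label{thm1.1}
There are absolute constants $n_0$ and $\delta>0$ with the following property. Let $h\neq0$ be an integer, let $N\geq2$, and let $\cB$ be a box with sides contained in $[-N,N]$. If $n\geq n_0$, then
\[ |V_h(\Z)\cap\cB|=\nu_h(\cB)+O_{n,\eps}(N^{D-1+\eps}). \]
For every $n\geq6$, the same formula holds with error term $O_n(N^{D-\delta})$.
\end{theorem}

For the full cube, the main term is $\gg N^{D-\eps}$ whenever $|h|\leq N^n/2$, see Lemma \ref{lem6.3}. The constant $n_0$ is effective but large, and we have not computed it. We do not obtain the optimal exponent for $n<n_0$. For fixed $h$, Theorem \ref{thm1.1} takes the following form.

\begin{corollary}\label{cor1.2}
Let $n\geq n_0$ and $h\neq0$. There exists $c_{n,h}>0$ such that, for real $N\geq2$,
\[ \cN(h,N)=c_{n,h}N^D+O_{n,h,\eps}(N^{D-1+\eps}). \]
The error term is not $o(N^{D-1})$.
\end{corollary}

Let us compare this with earlier work. For fixed $h$, an error term $O(N^{D-\kappa})$ with an unspecified $\kappa>0$ follows from the theory of Benoist--Oh \cite{BO}. See also Browning--Gorodnik \cite{BG} for uniformity in congruence conditions. For $\SL_n(\Z)$ ordered by the Frobenius norm, which amounts to a single positive definite class ordered by trace, Blomer--Lutsko \cite{BL} save a power of $N$ whose exponent tends to $0.853\ldots$ as $n\to\infty$. Estimates in skew regions, motivated by arithmetic statistics, were obtained by Shankar--Siad--Swaminathan \cite{SSS} and recently by Tang \cite{Ta}. We know of no earlier determination of the correct exponent for $V_h$ in any dimension $n\geq3$.

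The range $|h|\asymp N^n$ is known as Linnik's problem. Binary forms were treated by Duke \cite{Du}. In higher dimension there are ineffective results of Eskin--Oh \cite{EO} and Oh \cite{Oh}, and effective results of Einsiedler--Margulis--Venkatesh \cite{EMV} and Einsiedler--Margulis--Mohammadi--Venkatesh \cite{EMMV}, again with unspecified exponents depending on $n$. Our second theorem gives a saving whose exponent grows linearly with $n$, in all ranges of $h$ at once.

The Lie algebra $\mathfrak{sl}_n(\R)$ acts on functions on $V_h(\R)$ by differentiating $S\mapsto \gamma^TS\gamma$. We say that $f$ is \emph{$(N,t)$-smooth} if it is supported on matrices with entries $O(N)$, and $\sX_1\cdots\sX_lf\ll_l t^l$ for all $l\geq0$ and all $\sX_i\in\mathfrak{sl}_n(\R)$ of norm at most $1$. For example, $W(S/N)$ is $(N,1)$-smooth for any fixed $W\in C_c^\infty(\Sym_n(\R))$.

\begin{theorem}\label{thm1.3}
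Let $n\geq6$, $h\neq0$ and $1\leq t\leq N$. If $f$ is $(N,t)$-smooth, then, uniformly in $h$,
\[ \sum_{S\in V_h(\Z)}f(S)=\int f\d\nu_h+O\big(t^{O(n)}N^{D-(n-5)/4+\eps}\big). \]
\end{theorem}

\subsection*{Proof ideas}
Let $C$ be the leading $(n-2)\times(n-2)$ block of $S$, and let $T$ be its $2\times2$ Schur complement. Apart from the equation $\det C\det T=h$, the two blocks interact only through a pair of elements of the finite group $\Z^{n-2}/C\Z^{n-2}$. We may therefore exchange $C$ for any matrix with the same determinant and an isometric group, and leave $T$ unchanged. This is the gluing of lattices along discriminant forms, as in Nikulin \cite{Ni}.

After Poisson summation, this symmetry turns each non-zero frequency into a bilinear form whose kernel is a character of the finite group. Orthogonality reduces its estimation to averages of greatest common divisors. For $2\times2$ matrices, the use of complete sums and gcd averages in place of Kloosterman sum bounds appears in work of Chapman--Mudgal \cite[\S8]{CM}.

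It follows that the counting measure is almost invariant under unipotent subgroups which generate $\SL_n(\R)$. Passing from almost invariance to equidistribution is also the strategy of \cite{EMV}. Here it lets us move a test function to infinity, where the qualitative results of \cite{EM,BR} identify the main term. This proves Theorem \ref{thm1.3}.

For Theorem \ref{thm1.1}, a bounded number of entries must be resolved at unit scale, and this calls for a minor arc estimate. We use the symmetry a second time. After Cauchy's inequality, two blocks with isometric discriminant groups glue to a unimodular lattice, and Weyl differencing on that lattice supplies the cancellation.

\subsection*{Outline}
Section \ref{sec2} collects some preliminary lemmas, and \S\ref{sec3} gives upper bounds for the number of matrices with prescribed minors. The bilinear estimate is proved in \S\ref{sec4} and leads to Theorem \ref{thm1.3} in \S\ref{sec5}. We study the densities in the main term in \S\ref{sec6} and the minor arcs in \S\ref{sec7}. Theorem \ref{thm1.1} and Corollary \ref{cor1.2} are deduced in \S\ref{sec8}.

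\subsection*{Notation}
Implicit constants may depend on $n$, on $\eps$, and on the implicit constants in our hypotheses, but not on $h$ unless indicated. There is one important exception: \emph{a constant hidden in an exponent, as in $t^{O(n)}$ or $N^{O(1)}$, is absolute}. We assume that $N\geq2$ and $0<|h|\ll N^n$, since there is nothing to count for larger $h$. We abbreviate $V_h,\omega_\infty,\nu_h$ to $V,\omega,\nu$.

We write $|\cdot|$ for the maximum norm, $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance to the nearest integer, and $(a,b)$ or $(a,b,c)$ for a greatest common divisor. We put $S[\gamma]=\gamma^TS\gamma$, and let $d_j=d_j(S)$ be the leading $j\times j$ minor, with $d_0=1$. Linear forms on $\Sym_n$ are written $A\cdot S=\sum_{i\leq j}A_{ij}S_{ij}$, and $A(v)$ means $A\cdot vv^T$. For rectangular matrices, $K\cdot Y=\operatorname{tr}K^TY$. We use standard facts about reduced bases and dual lattices from \cite{Ca}.

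\section{Preliminaries}\label{sec2}

For non-zero integers $a,b,y$ and $M\geq1$, we have the elementary bounds
\begin{equation}\label{eq2.1}
\sum_{0<|y|\leq M}\frac{(y,a)}{|y|}\ll(M|a|)^\eps\qquad\text{and}\qquad (a,y)(y,b)\leq(a,b)(y,ab).
\end{equation}

A non-singular $C\in\Sym_j(\Z)$ has a \emph{discriminant group} $G_C=\Z^j/C\Z^j$ of order $|\det C|$. It carries the non-degenerate form $\langle x,x'\rangle=x^TC^{-1}x'\in\Q/\Z$. For a tuple $X$ of elements of $G_C$, we write $\Gram X$ for its Gram matrix modulo $1$. The \emph{type} of $C$ consists of $\det C$ and the isometry class of $G_C$.

\begin{lemma}\label{lem2.1}
For $j\leq n$, there are $O(|d|^\eps)$ types with determinant $d$.
\end{lemma}

\begin{proof}
By Wall's classification \cite{Wa}, the $p$-part of $G_C$ is an orthogonal sum of at most $n$ groups of the shape $\Z/p^a\Z$ or $(\Z/2^a\Z)^2$, each carrying one of a bounded number of forms. The divisor bound finishes the proof.
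\end{proof}

The next lemma will be applied at every place of $\Q$.

\begin{lemma}\label{lem2.2}
Let $F$ be $\R$ or $\Q_p$. Let $P$ be a quadratic form on $F^j$ in which $x_j^2$ has coefficient $c$, and let $a\in F$ and $b\in F^\times$. The set $E=\{x:|x|\leq1,\ |P(x)-a|\leq|b|\}$ has measure
\[ \ll_j |b|\max\{|a|,|b|\}^{-1/2}\max\{|a|,|b|,|c|\}^{-1/2}. \]
\end{lemma}

\begin{proof}
Factorising $P$ as a polynomial in $x_j$ over $\overline F$ shows that the set $\{|x|\leq1:|P(x)|\leq r\}$ has measure $\ll(r/\max\{r,|c|\})^{1/2}$. This suffices when $|a|\leq8|b|$.

Otherwise, there are $\gg|a/b|$ scalars $u$, lying in $[1/2,1]$ or in $\Z_p^\times$, such that the balls of radius $|b|$ about the points $u^2a$ are disjoint. The dilates $uE$ are then disjoint, have measure comparable to that of $E$, and lie in the above set with $r=2|a|$.
\end{proof}

Bordering $C\in\Sym_j$ by a column $x$ and a corner entry $z$ gives
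\begin{equation}\label{eq2.2}
d_{j+1}=d_jz-\adj(C)[x].
\end{equation}
For non-singular integral $C$, let $\rho(C,a)$ count the $x\in G_C$ with $\adj(C)[x]\equiv-a\pmod{d_j}$. The coefficient of $x_j^2$ in $\adj(C)[x]$ is $d_{j-1}$. Hence Lemma \ref{lem2.2}, applied at the primes dividing $d_j$, gives
\begin{equation}\label{eq2.3}
\rho(C,a)\ll|d_j|^\eps(d_j,a)^{1/2}(d_{j-1},d_j,a)^{1/2}.
\end{equation}

Finally, we record the qualitative counting theorem. A sequence of sets $\Omega_i\subset V(\R)$ with $\omega(\Omega_i)\to\infty$ is \emph{well-rounded} if, for each $\eps>0$, the translates of $\partial\Omega_i$ by some neighbourhood of the identity in $\SL_n(\R)$ cover measure at most $\eps\omega(\Omega_i)$ for all $i$.

\begin{lemma}\label{lem2.3}
Fix $n\geq3$, $h\neq0$ and a periodic function $\chi$ on $\Sym_n(\Z)$. There is a function $c_\chi$ on $V(\R)$, depending only on the signature, such that
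\[ \omega(\Omega_i)^{-1}\sum_{S\in V(\Z)\cap\Omega_i}\chi(S)\to c_\chi \]
for every well-rounded sequence of sets of matrices of one signature. Moreover, $c_1=\fS_h^++\fh_\infty\fS_h^-$.
\end{lemma}

Indeed, $V(\Z)$ is a finite union of orbits of any congruence subgroup, and the stabilisers are lattices in special orthogonal groups \cite{BHC}. The first assertion is \cite[Theorem 1.4]{EM} applied to each orbit. The second is Siegel's weight formula in the form given in \cite[\S\S4--5]{BR}, where the density function of $V$ is $1+\prod_v\fh_v$. Translates of well-rounded sequences are well-rounded, so $c_\chi$ is unchanged when $\chi(S)$ is replaced by $\chi(S[\gamma])$ with $\gamma\in\SL_n(\Z)$.

\section{Matrices with prescribed minors}\label{sec3}

We need upper bounds which survive a change of basis. Let $m\leq n$ and $1\leq t\leq N^{O(1)}$, and fix weights $w_1,\dots,w_m\geq1$ with $w_1\cdots w_m\ll t$. We call a symmetric integer matrix of size at most $m$ \emph{bounded} if its $(i,j)$ entry is $O(Nw_iw_j)$. Its minors then satisfy $d_j\ll t^2N^j$. In this section, $X\lesssim Y$ means $X\ll t^{O(n)}N^\eps Y$.

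For integers $d_i,\dots,d_j$, not all zero, put
\[ g(d_i,\dots,d_j)=\frac{\gcd(d_i,\dots,d_j)}{\max_{i\leq l\leq j}|d_l|N^{-l}}. \]
Including a further argument cannot increase $g$. By \eqref{eq2.1}, for $0<|d_j|\ll t^2N^j$ and $l=j\pm1$,
\begin{equation}\label{eq3.1}
\sum_{0<|d_l|\ll t^2N^l}g(d_j,d_l)\ll N^{l+\eps}.
\end{equation}

\begin{lemma}\label{lem3.1}
Let $1\leq j<m$, and let $C\in\Sym_j(\Z)$ be bounded and non-singular. The number of bounded matrices of size $j+1$ with leading block $C$ and a given determinant $d_{j+1}$ is
\[ \ll N^\eps t^2w_{j+1}^{n+2}\,g(d_j,d_{j+1})^{1/2}g(d_{j-1},d_j,d_{j+1})^{1/2}. \]
\end{lemma}

\begin{proof}
Write $w=w_{j+1}$ and $\delta_l=|d_l|N^{-l}$. By \eqref{eq2.2}, the column $x$ determines $z$. It lies in one of $\rho(C,d_{j+1})$ cosets of $C\Z^j$, and in the region
\[ x_i\ll Nw_iw,\qquad \adj(C)[x]+d_{j+1}\ll|d_j|Nw^2. \]
Adding $Cy$ to $x$, where $0\leq y_i<1/w_i$, affects only the implicit constants. Each coset therefore contributes $\ll t|d_j|^{-1}$ times the volume of a region of this shape. We rescale it to the unit cube and apply Lemma \ref{lem2.2} with $|a|=\delta_{j+1}$, $|b|\asymp w^2\delta_j$ and $|c|\gg\delta_{j-1}$. The contribution of a coset is
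\[ \ll t^2w^{j+2}\max\{\delta_j,\delta_{j+1}\}^{-1/2}\max\{\delta_{j-1},\delta_j,\delta_{j+1}\}^{-1/2}. \]
Now use \eqref{eq2.3}.
\end{proof}

Let $R(d_i,\dots,d_j)$ be the number of bounded $j\times j$ matrices having the indicated minors.

\begin{lemma}\label{lem3.2}
If $d_j\neq0$, then $R(d_j)\lesssim N^{\binom j2}$ and $R(d_j,d_{j+1})\lesssim N^{\binom j2}g(d_j,d_{j+1})^{1/2}$.
\end{lemma}

\begin{proof}
A non-singular symmetric matrix has either a non-zero diagonal entry or a non-singular principal $2\times2$ block with zero diagonal. Apply this to successive Schur complements. We find that $d_1,\dots,d_j$ can all be made non-zero by permuting the first $j$ basis vectors, and then replacing $\mathbf e_i$ by $\mathbf e_i+\mathbf e_{i+1}$ for some disjoint pairs $\{i,i+1\}$. There are $O(1)$ such changes of basis, and each at worst replaces $t$ by $t^2$. We may thus assume that these minors are non-zero.

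By Lemma \ref{lem3.1}, and since $g(d_0,d_1)\leq1$, the number of matrices with given $d_1,\dots,d_{j+1}$ is
\[ \lesssim g(d_j,d_{j+1})^{1/2}\prod_{1\leq i<j}g(d_i,d_{i+1}). \]
Summing over $d_1,\dots,d_{j-1}$ in turn by \eqref{eq3.1} gives the second bound. The first follows in the same way.
\end{proof}

\begin{lemma}\label{lem3.3}
Let $\max\{2,m-3\}\leq j<m$, let $a\neq0$, and let $\cD\subset\Z$ be finite. The number of bounded $m\times m$ matrices with $d_m=a$ and $d_j\in\cD$ is
\[ \lesssim N^{\binom m2}\big((|\cD|+N)N^{-j}\big)^{1/2}. \]
\end{lemma}

\begin{proof}
Suppose first that $m=j+1$. The non-zero values of $d_j$ are handled by Lemma \ref{lem3.2}, Cauchy's inequality and \eqref{eq3.1}.

If $d_j=0$, then the leading block $C$ has corank one, and after a permutation we have $d_{j-1}\neq0$. Write $\adj C=cvv^T$, with $c\in\Z$ and $v\in\Z^j$ primitive. Then $d_{j-1}=cv_j^2$ and $a=-c(v\cdot x)^2$, so that $c\mid a$. Given $c$ and $v_j$, Lemma \ref{lem3.2} leaves $\lesssim N^{\binom{j-1}2+(j-1)/2}$ choices for $C$.

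The column $x$ lies in one of at most two cosets of $v^\perp\cap\Z^j$. This lattice has covolume at least $|v_j|$, and contains $j-1$ independent columns of $C$, each of length $O(t^2N)$. Hence there are $\lesssim N^j/|v_j|$ choices for $(x,z)$. Summing over $c$ and $v_j$ gives $\lesssim N^{\binom m2-(j-1)/2}$, as required.

For $m=j+2$ and $m=j+3$ we use induction. The matrices with $d_{m-1}=0$ are covered by the case just treated. For the others, we apply the inductive hypothesis for each value of $d_{m-1}$, and then use Lemma \ref{lem3.1} and \eqref{eq3.1}.
\end{proof}

The weights will arise as follows. Call an integer matrix \emph{primitive} if its columns extend to a basis of the integer lattice.

\begin{lemma}\label{lem3.4}
Let $r\in\{1,2\}$, and let $K_0\in\Z^{m\times r}$ be primitive with $|K_0|\ll t$. There exists $\gamma\in\GL_m(\Z)$, the product of whose column lengths is $\ll t^{O(1)}$, with the following property. For non-singular $C\in\Sym_m(\Z)$, the minors $d_{m-r},\dots,d_m$ of $C[\gamma]$ are determined by $\det C$ and $C^{-1}[K_0]$.
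\end{lemma}

\begin{proof}
Take a reduced basis of $K_0^\perp\cap\Z^m$, which has covolume $O(t^r)$. Append $r$ integer vectors dual to the columns of $K_0$, reduced modulo this lattice. Then $C^{-1}[K_0]$ is the lower right $r\times r$ block of $C[\gamma]^{-1}$, and the claim follows from Jacobi's identity for complementary minors.
\end{proof}

\section{A bilinear estimate}\label{sec4}

From now on $n\geq6$ and $k=n-2$. A symmetric matrix with non-singular leading $k\times k$ block $C$ can be written uniquely as
\[ S(C,Y,T)=\begin{pmatrix}C&X\\X^T&Z\end{pmatrix},\qquad X=CY,\quad Z=T+C[Y], \]
with $Y\in\R^{k\times2}$ and $T\in\Sym_2(\R)$. Putting $d=\det C$, the equation $\det S=h$ becomes $\det T=h/d$. Translating $Y$ corresponds to the action of a unipotent subgroup of $\SL_n(\R)$, and integer translations preserve $V(\Z)$.

We begin by counting solutions of the equation for $T$.

\begin{lemma}\label{lem4.1}
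Let $C\in\Sym_k(\Z)$ have determinant $d\neq0$, and let $H\geq1$, with $|C|,H\ll N^{O(1)}$. For $X=(x_1,x_2)\in G_C^2$, let $\cT(X)$ be the set of $T$ such that $|T|\leq H$, $\det T=h/d$ and $T\equiv-\Gram X\pmod 1$. Then
\begin{gather}
|\cT(X)|\ll N^\eps H,\qquad \sum_X|\cT(X)|\ll N^\eps H|d|(d,h),\label{eq4.1}\\
\sum_{x_1}\Big(\sum_{x_2}|\{T\in\cT(x_1,x_2):T_{11}\neq0\}|\Big)^2\ll N^\eps H^2|d|(d,h)^2.\label{eq4.2}
\end{gather}
\end{lemma}

\begin{proof}
Given $X$, each entry of $T$ takes $O(H)$ values. The entries of $dT$ are integers satisfying $(dT_{11})(dT_{22})=hd+(dT_{12})^2$. The right-hand side vanishes for at most two values of $T_{12}$, so the divisor bound gives the first estimate.

Next, fix a non-zero value of $a=dT_{11}$, which is the determinant of the leading block $B$ of size $n-1$. By \eqref{eq2.3}, there are $\rho(C,a)\ll N^\eps(d,a)$ choices for $x_1$, and a representative for $x_1$ determines $B$. The next column lies in one of
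\[ \rho(B,h)\ll N^\eps(a,h)^{1/2}(d,a,h)^{1/2} \]
classes modulo $B\Z^{n-1}$. Within such a class, the pair $(x_2,T)$ is determined by $T_{12}$, which runs over a progression with difference $T_{11}$.

For the second bound in \eqref{eq4.1}, one of three changes of basis in $\Z^2$ ensures that $|T_{11}|\gg|T|$. The progression then has $O(1)$ relevant terms. The total is $\ll N^\eps\sum_{0<|a|\ll H|d|}(d,a)(a,h)$, and we conclude by \eqref{eq2.1}.

In general, $T_{12}^2$ lies in an interval of length $2H|T_{11}|$, so the progression has $O((H|d/a|)^{1/2})$ relevant terms. For each $x_1$ there are $O(H)$ values of $a$. By Cauchy's inequality, the left-hand side of \eqref{eq4.2} is
\[ \ll N^\eps H\sum_{0<|a|\leq H|d|}(d,a)(a,h)(d,h)\frac{H|d|}{|a|}, \]
and \eqref{eq2.1} applies again.
\end{proof}

The following proposition says that $Y$ is uniformly distributed, even in the presence of an arbitrary weight on $C$.

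\begin{proposition}\label{prop4.2}
Let $1\leq q,t\leq N$ and $1\leq L\leq N^{10}$. Let $\chi(S)=e(a\cdot S/q)$ with $a$ integral, and let $f$ be $(N,t)$-smooth. Let $\alpha$ be a function on $\Sym_k(\Z)$ which is bounded by $1$ and vanishes on singular matrices. Suppose that, whenever $\alpha(C)\neq0$, each function $Y\mapsto f(S(C,Y,T))$ is supported in a set of volume $O(L)$ on which $|Y|\ll L$. Put $\bar f(C,T)=\int f(S(C,Y,T))\d Y$. Then
\begin{multline*}
\sum_{S\in V(\Z)}\alpha(C)\chi(S)f(S)=q^{-2k}\sum_{\substack{S\in V(\Z)\\Y\in[0,q)^{k\times2}}}\alpha(C)\chi(S)\bar f(C,T)\\
+O\big((qt)^{O(n)}L^{O(1)}N^{D-(n-5)/4+\eps}\big).
\end{multline*}
\end{proposition}

\begin{proof}
Put $P=qtN^\eps$. In this proof, $\lesssim$ suppresses a factor $P^{O(n)}L^{O(1)}$. By Poisson summation over translations of $Y$ by $q\Z^{k\times2}$, the left-hand side equals
\[ q^{-2k}\sum_{K\in\Z^{k\times2}}\ \sum_{\substack{S\in V(\Z)\\Y\in[0,q)^{k\times2}}}\alpha(C)\chi(S)e(K\cdot Y/q)\hat f(C,K/q,T), \]
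where the Fourier transform is taken in $Y$. Only $|C|\ll N$ and $|T|\ll NL$ contribute. The frequency $K=0$ gives the main term, and those with $|K|>P$ are negligible by partial integration. It remains to bound the contribution of a single $K$ with $0<|K|\leq P$. Let $r$ be its rank, and write $K=K_0K_1$, where $K_0\in\Z^{k\times r}$ is primitive, $K_1\in\Z^{r\times2}$, and $|K_0|,|K_1|\ll P^{O(1)}$.

When $r=1$, let $v\in\Z^2$ be a primitive vector proportional to $K_1^T$. In this case we discard the terms with $T[v]=0$. For each orbit of the integer translations, $\int|f|\d Y$ is bounded by a constant times the number of points of the orbit with $|S|\ll N$. Also, $T[v]=0$ means that $d_{n-1}=0$ after a change of the last two basis vectors. By Lemma \ref{lem3.3}, the discarded terms contribute $\lesssim N^{D-(n-2)/2}$.

\emph{Separating the variables.} For $\gamma\in\SL_2(\R)$ we have
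\[ S(C,Y,T[\gamma])=S(C,Y\gamma^{-1},T)[\diag(I,\gamma)]. \]
The derivatives of $\hat f$ of order $l$ along this action on $T$ are therefore $O(L(tL)^l)$. The matrices $T$ which occur satisfy $N^{-k}\ll|T|\ll NL$. We partition them smoothly into $O(\log N)$ pieces. On each piece, in one of three bases, $T_{11}$ lies in a dyadic interval and $|T_{11}|\gg|T|$. Expanding in a Fourier series in the two coordinates $\log|T_{11}|$ and $T_{12}/T_{11}$ expresses $\hat f$ as a combination of products $\alpha'(C)\psi(T)$, with $|\alpha'|,|\psi|\leq1$ and coefficients of total mass $\ll(tL)^{O(1)}\log N$. It thus suffices to show that
\[ \Sigma=\sum_{\substack{S\in V(\Z),\ |C|\ll N\\Y\in[0,q)^{k\times2}}}\alpha(C)\psi(T)\chi(S)e(K\cdot Y/q)\lesssim N^{D-(k-3)/4}. \]
Here $\psi$ is supported on $|T|\ll NL$, and on $T[v]\neq0$ if $r=1$.

\emph{The bilinear form.} We sort the matrices $C$ by the type of $qC$. For each type we fix a group $G$ with its form, together with isometries $\iota_C:G_{qC}\to G$. The matrix $X=CY$ runs over a complete set of representatives for $G_{qC}^2$, and we identify it with its image in $G^2$. Since $Z/q\equiv T/q+\Gram X\pmod1$, both the integrality of $Z$ and its class modulo $q$ depend only on $T$ and $X\in G^2$. Let $a_X$ and $a_Z$ be the blocks of $a$ paired with $X$ and $Z$. Then
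\[ \beta(X)=\sum_{\substack{\det T=h/d\\Z\text{ integral}}}\psi(T)e(a_Z\cdot Z/q) \]
is the same function on $G^2$ for every $C$ of the given type. Moreover,
\[ e\big((a_X\cdot X+K\cdot Y)/q\big)=e\big(\langle\xi_1,x_1\rangle+\langle\xi_2,x_2\rangle\big),\qquad (\xi_1,\xi_2)=\xi_C:=\iota_C(K+Ca_X). \]
Writing $\hat\beta$ for the unnormalised Fourier transform on $G^2$, we obtain
\[ |\Sigma|\leq\sum_{\text{types}}\sum_C|\hat\beta(\xi_C)|. \]
We have $D=\binom k2+2k+1$ and $0<|d|\ll N^k$. By Lemma \ref{lem2.1} and \eqref{eq2.1}, it is enough to prove, for each type, that
\begin{equation}\label{eq4.3}
\sum_C|\hat\beta(\xi_C)|\lesssim(d,h)N^{\binom k2+k+1-(k-3)/4}.
\end{equation}
By \eqref{eq4.1}, we have $|\hat\beta|\lesssim(d,h)N^{k+1}$. We may therefore discard any set of $\lesssim N^{\binom k2-(k-3)/4}$ matrices $C$.

Take $\gamma$ from Lemma \ref{lem3.4}, and put $d'=d_{k-1}(C[\gamma])$ and $d''=d_{k-2}(C[\gamma])$. By Lemma \ref{lem3.3}, we may assume that $d'd''\neq0$. Observe that
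\[ \Gram(q\xi_C)\equiv qC^{-1}[K]\pmod1, \]
and that $|C^{-1}[K_0]|\lesssim N^{k-1}/|d|$. Consequently, $\xi_C$ determines $C^{-1}[K_0]$ up to $\lesssim(N^k/|d|)^{r(r+1)/2}$ possibilities. The same is then true of $d'$ when $r=1$, and of the pair $d'',d'$ when $r=2$. Let $\mu(\xi)$ be the number of undiscarded $C$ with $\xi_C=\xi$.

\emph{Rank one.} By Cauchy's inequality, Lemma \ref{lem3.2} and \eqref{eq3.1},
\[ \sum_\xi\mu(\xi)^2\lesssim\frac{N^k}{|d|}\sum_{d'\neq0}R(d',d)^2\lesssim\frac{N^k}{|d|}N^{2\binom k2-(k-1)}. \]
Each $\xi_C$ lies in one of at most $q^{2k}$ cosets $\zeta+Gv^T$ with $q\zeta=0$. On such a coset we apply Parseval's identity, and then \eqref{eq4.2} in a basis of $\Z^2$ beginning with $v$. This gives
\[ \sum_{\xi\in\zeta+Gv^T}|\hat\beta(\xi)|^2\leq|G|\sum_{x\in G}\Big(\sum_{Xv=x}|\beta(X)|\Big)^2\lesssim N^2d^2(d,h)^2. \]
Cauchy's inequality now yields \eqref{eq4.3}, with $(k-1)/2$ in place of $(k-3)/4$.

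\emph{Rank two.} Put $g_1=g(d'',d')$, $g_2=g(d',d)$ and $g_3=g(d'',d',d)$. Lemmas \ref{lem3.1} and \ref{lem3.2} and the bound \eqref{eq3.1} show that
\[ R(d'',d',d)\lesssim N^{\binom{k-2}2}(g_1g_2g_3)^{1/2},\qquad\sum_{d',d''\neq0}g_1g_2\lesssim N^{2k-3}. \]
Note that $\binom{k-2}2+2k-3=\binom k2$, and put $M=N^{(k-3)/2}$. As $g_3^2\leq g_1g_2$, there are $\lesssim N^{\binom k2}M^{-1/2}$ matrices $C$ with $g_3>M$, and we discard them. For the rest,
\[ \sum_\xi\mu(\xi)^2\lesssim(N^k/|d|)^3MN^{2\binom k2-(2k-3)}. \]
On the other hand, Parseval's identity and \eqref{eq4.1} give
\[ \sum_{\xi\in G^2}|\hat\beta(\xi)|^2=|G|^2\sum_X|\beta(X)|^2\lesssim N^2|d|^3(d,h). \]
By Cauchy's inequality, the remaining terms in \eqref{eq4.3} contribute
\[ \lesssim(d,h)^{1/2}M^{1/2}N^{\binom k2+k+1-(k-3)/2}, \]
which is acceptable.
\end{proof}

\section{Proof of Theorem \ref{thm1.3}}\label{sec5}

We prove a twisted version of the theorem. Throughout this section, $\chi(S)=e(a\cdot S/q)$ with $a$ integral, $1\leq q,t\leq N$, and
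\[ \Sigma_\chi(f)=\sum_{S\in V(\Z)}\chi(S)f(S),\qquad E(N)=(qt)^{O(n)}N^{D-(n-5)/4+\eps}. \]

\begin{proposition}\label{prop5.1}
If $f$ is $(N,t)$-smooth, then $\Sigma_\chi(f)=\int c_\chi f\d\omega+O(E(N))$.
\end{proposition}

Theorem \ref{thm1.3} is the case $q=1$. Let $\Delta_j(S)$ be the Euclidean norm of the vector of $j\times j$ minors of $S$. It is comparable to the product of the $j$ largest singular values. We call a non-singular matrix $S$ \emph{pivoted} if, for every $j$, all its principal $j\times j$ minors are $\gg\Delta_j(S)$ in absolute value.

\begin{lemma}\label{lem5.2}
There are a finite set $\Gamma\subset\SL_n(\Z)$ and a partition of unity $(\psi_\gamma)_{\gamma\in\Gamma}$ on the non-singular symmetric matrices, with bounded $\mathfrak{sl}_n$-derivatives of each order, such that $S[\gamma]$ is pivoted on the support of $\psi_\gamma$.
\end{lemma}

\begin{proof}
The quadratic form $Q_j=\wedge^jS/\Delta_j(S)$ has norm $1$ and is diagonal in an orthonormal basis of decomposable vectors. Forms with these two properties make up a compact set. For each of them, and each index set $I$ of size $j$, the polynomial $\gamma\mapsto Q_j[\bigwedge_{i\in I}\gamma\mathbf e_i]$ does not vanish identically on $\SL_n$.

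Now $\SL_n$ is irreducible and $\SL_n(\Z)$ is Zariski dense in it. By compactness, there is a finite set $\Gamma$ such that, for every $S$, all these polynomials are bounded away from zero at some $\gamma\in\Gamma$. We build the $\psi_\gamma$ from smooth functions of the ratios $\det(S[\gamma]_{I\times I})/\Delta_j(S)$. These ratios have bounded derivatives, because the span of the $j\times j$ minors is stable under $\mathfrak{sl}_n$.
\end{proof}

Replacing $S$ by $S[\gamma^{-1}]$ changes $\chi$ into another character modulo $q$ with the same $c_\chi$. In both of the following proofs, we may therefore assume that $f$ is supported on pivoted matrices.

\begin{lemma}\label{lem5.3}
If $f$ is $(N,t)$-smooth and $\sX\in\mathfrak{sl}_n(\R)$ is bounded, then $\Sigma_\chi(\sX f)\ll E(N)$.
\end{lemma}

\begin{proof}
Suppose that $\sX$ is an elementary matrix $E_{ij}$ with $i\neq j$. After permuting the indices, we have $i\leq k<j$. Then $\sX f$ is a derivative in one coordinate of $Y$, so its integral over $Y$ vanishes. Cramer's rule gives $|Y|\ll1$ for pivoted matrices, and the claim follows from Proposition \ref{prop4.2} with $L=1$.

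The diagonal matrices of trace zero are spanned by the commutators $[E_{ij},E_{ji}]$. For these, we apply the first case to $t^{-1}E_{ij}f$ and $t^{-1}E_{ji}f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop5.1}]
Let $\mathsf B\subset\SL_n(\R)$ be the group of upper triangular matrices with positive diagonal. Call $\Theta=\diag(\theta_1,\dots,\theta_n)\in V(\R)$ \emph{standard} if $|\theta_1|\geq\dots\geq|\theta_n|$ and $|\theta_1|,\dots,|\theta_{n-1}|$ are integer powers of $2$. The map $b\mapsto\Theta[b]$ identifies $\mathsf B$ with an open subset of $V(\R)$. It identifies $\omega$ with $\kappa(\Theta)\d b$, where $\d b$ is a fixed right Haar measure and $\kappa(\Theta)=\prod_j|\theta_j|^{n-j}$.

Call a function $F$ on $\mathsf B$ \emph{regular} if it is supported in a fixed compact set and its derivatives of order $l$ are $O(t^l)$. Define $F_\Theta(\Theta[b])=F(b)$, and extend $F_\Theta$ by zero. As coordinates of $b$ we may take the numbers $\log|d_j(S)/d_j(\Theta)|$, together with certain ratios of $j\times j$ minors of $S=\Theta[b]$ to $d_j(S)$. On the support of $F_\Theta$ we have $|d_j(S)|\asymp\Delta_j(S)$, so these coordinates have bounded $\mathfrak{sl}_n$-derivatives. Hence $F_\Theta$ is $(N',t)$-smooth with $N'=\max\{N,|\theta_1|\}$.

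Conversely, for pivoted $S$ the numbers $|d_j/d_{j-1}|$ are comparable to the singular values. On the support of $f$, these lie between $N^{1-n}$ and $N$, up to constants. A smooth dyadic partition therefore splits $f$ into $O((\log N)^n)$ functions $F_\Theta$, with $F$ regular, $\Theta$ standard and $|\theta_1|\ll N$. It suffices to treat one of them.

Fix $\Phi\in C_c^\infty(\mathsf B)$ with integral $1$. A compactly supported function with integral zero is the divergence of a compactly supported vector field, as one sees by integrating in one coordinate at a time. Right translations preserve $\d b$, so
\[ F-\Big(\int F\Big)\Phi=\sum_i\sX_iF^{(i)}, \]
where the $\sX_i$ form a basis of the Lie algebra of $\mathsf B$ and the $F^{(i)}$ are regular. Put $c(\Theta)=\Sigma_\chi(\Phi_\Theta)/\kappa(\Theta)$. For every standard $\Theta$ and regular $F$, Lemma \ref{lem5.3} gives
\begin{equation}\label{eq5.1}
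\Sigma_\chi(F_\Theta)=c(\Theta)\int F_\Theta\d\omega+O(E(N')).
\end{equation}
Suppose that a standard $\Theta'$ is obtained from $\Theta$ by doubling some of $\theta_1,\dots,\theta_{n-1}$ and adjusting $\theta_n$. Then $\Phi_{\Theta'}$ has the form $F_\Theta$, and so
\[ c(\Theta')-c(\Theta)\ll E(N')/\kappa(\Theta). \]

Let $N_1\asymp N$ be a power of $2$ exceeding $|\theta_1|$. We double $\theta_1$ until $|\theta_1|=N_1$, and then do the same with $\theta_2,\dots,\theta_{n-1}$ in turn. This takes $O(\log N)$ steps, during which $\kappa$ increases to $N_1^D$. After that, we double all $n-1$ entries simultaneously and indefinitely. For small $\eps$,
\[ \sum_{i\geq0}E(2^iN)(2^iN)^{-D}\ll E(N)N^{-D}. \]
Along the resulting sequence $\Theta_i$, the numbers $c(\Theta_i)$ therefore converge, and their limit differs from $c(\Theta)$ by $O(E(N)\log N/\kappa(\Theta))$.

It remains to identify the limit. Let $\Omega\subset\mathsf B$ be a coordinate box. The derivative bounds above show that elements of $\SL_n(\R)$ near the identity move $b$ only slightly, uniformly in $i$. Thus the sets $\Theta_i[\Omega]$ are well-rounded. Approximating $\Phi$ uniformly by step functions, and applying Lemma \ref{lem2.3} to both $\chi$ and $1$, we find that the limit is $c_\chi$. Substituting this into \eqref{eq5.1} completes the proof.
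\end{proof}

\section{The singular series and real density}\label{sec6}

Fix $W\in C_c^\infty(\Sym_n(\R))$, and put $W_A(S)=W(S/N)e(A\cdot S)$. This function is $(N,1+N|A|)$-smooth.

Scaling by $N$ carries $\omega$ to $N^D$ times the corresponding measure on the hypersurface $\det S=\lambda$, where $\lambda=h/N^n$. Write a point of that hypersurface as $\diag(\lambda_1,\dots,\lambda_n)[o]$, with $o$ orthogonal and $\lambda_n$ of least modulus. By Weyl's integration formula, the measure is a constant multiple of
\begin{equation}\label{eq6.1}
\prod_{i<j<n}|\lambda_i-\lambda_j|\prod_{i<n}|1-\lambda_n/\lambda_i|\d\lambda_1\cdots\d\lambda_{n-1}\d o.
\end{equation}
In the next two proofs, $B$ is the leading block of $S$ of size $n-1$. For $y\in\R^{n-1}$, we let $u_y$ be the unipotent matrix which sends $\mathbf e_n$ to $\mathbf e_n+y$ and fixes the other basis vectors. Note that $A\cdot S[u_y]-A_{nn}B[y]$ is an affine function of $y$.

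\begin{lemma}\label{lem6.1}
The integral of $W_A\d\omega$ over the matrices of any one signature is $\ll N^D(1+N|A|)^{-(n-1)/4}$.
\end{lemma}

\begin{proof}
We rescale to $N=1$, and rotate so that $|A_{nn}|\gg|A|$. We then replace $S$ by $S[u_y]$ and average over $y$ against a fixed bump function. By Parseval's identity and the Fresnel integral, the integral over $y$ is
\[ \ll\min\{1,|\det(A_{nn}B)|^{-1/2}\}\ll(1+|A|)^{-(n-1)/4}|\det B|^{-1/4}. \]
Now $\det B=\adj(S)[\mathbf e_n]$. By Lemma \ref{lem2.2} with $a=0$, the average of $|\det B|^{-1/4}$ over $o$ is $\ll|\lambda_1\cdots\lambda_{n-1}|^{-1/4}$. The density in \eqref{eq6.1} is bounded on bounded sets, so the remaining integral is $O(1)$.
\end{proof}

\begin{lemma}\label{lem6.2}
Let $\chi(S)=e(a\cdot S/q)$, where $q\leq N$ and the entries of $a$ have no factor in common with $q$. Then
\[ c_\chi\ll N^\eps\big(q^{-(n-1)/4}+q^{O(n)}N^{-(n-5)/4}\big). \]
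In particular, $c_1\ll N^\eps$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, the form $a(v)$ takes a value coprime to $q$ at some primitive vector. We may therefore assume that $(a_{nn},q)=1$. Let $\tilde\chi(S)$ be the average of $\chi(S[u_y])$ over $y$ modulo $q$. This is a Gauss sum, and
\[ |\tilde\chi(S)|^2\leq q^{1-n}|\{y\bmod q:2By\equiv0\}|\ll q^{1-n}(\det B,q^{n-1}). \]
Apply Lemma \ref{lem3.3} to the values of $\det B$ for which this gcd exceeds $q^{(n-1)/2}$, and Lemma \ref{lem3.2} to the remaining matrices. We obtain
\[ \sum_{S\in V(\Z),\ |S|\ll N}|\tilde\chi(S)|\ll N^{D+\eps}q^{-(n-1)/4}. \]
Each character in the average defining $\tilde\chi$ has density $c_\chi$. The lemma follows on applying Proposition \ref{prop5.1} to these characters and to $\Phi_\Theta$, where $\Theta$ has the required signature and $|\theta_1|=\dots=|\theta_{n-1}|\asymp N$.
\end{proof}

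These two lemmas and Fourier inversion show that any $R<(n-1)/4$ distinct entries $S_{ij}$, $i\leq j$, have a bounded joint density. More precisely, for $H>0$,
\begin{equation}\label{eq6.2}
\nu\{|S|\ll N: R\text{ given entries lie in given intervals of length }H\}\ll N^{D+\eps}(H/N)^R.
\end{equation}

\begin{lemma}\label{lem6.3}
If $|h|\leq N^n/2$, then $\nu\{|S|\leq N\}\gg|h|^{-\eps}N^D$. For fixed $h$, there exists $c_{n,h}>0$ such that $\nu\{|S|\leq N\}=c_{n,h}N^D+O_h(N^{D-1}\log N)$.
\end{lemma}

\begin{proof}
For $p\nmid2h$, the Euler factor of $\fS_h^+$ is $1+O(p^{-2})$, by the formulae for the orders of the finite classical groups. For every $p$, the points at which $d_1,\dots,d_{n-1}$ are units have measure $(1-1/p)^{n-1}$. Hence $\fS_h^+\gg|h|^{-\eps}$. Each value of $\fh_\infty$ is taken on a part of the cube of measure $\gg N^D$, as one sees near suitable diagonal matrices. Since $|\fS_h^-|\leq\fS_h^+$, the first assertion follows.

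For the second, put $\rho=|\lambda|^{1/n}\ll_h1/N$, so that $|\lambda_n|\leq\rho$. In \eqref{eq6.1}, replace $\lambda_n$ by $0$ and drop the conditions $|\lambda_i|\geq|\lambda_n|$. On a bounded set, this changes the density by $O(\rho\log N)$ in $L^1$, and it moves each matrix by $O(\rho)$. The resulting measure is independent of $\lambda$ and homogeneous of degree $D$, so the displacement also costs $O(\rho)$. Finally, $\fh_\infty$ is determined by the signs of $h,\lambda_1,\dots,\lambda_{n-1}$.
\end{proof}

\section{Error term analysis for Theorem \ref{thm1.1}}\label{sec7}

For the rest of the paper, $N$ is large and
\[ t=N^\eta,\qquad Q=t^3. \]
We choose the absolute constant $\eta>0$ so small that every factor $t^{O(n)}$ below is at most $N^{n/8}$, and so that $\eta\leq1/100$. We then take $n\geq n_0$, where $n_0$ is large in terms of $\eta$. This is legitimate because the constants in our exponents depend on neither $n$ nor $\eta$.

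Put $\Sigma(A)=\sum_{S\in V(\Z)}W_A(S)$. We estimate this sum for frequencies satisfying
\begin{equation}\label{eq7.1}
A_{ij}\ll t/N\qquad\text{whenever } j\geq n-1.
\end{equation}

\begin{proposition}\label{prop7.1}
Suppose that \eqref{eq7.1} holds, and that $\|2rA_{kk}\|>Q/N$ for all integers $1\leq r\leq Q$. Then $\Sigma(A)\ll N^{D-2}$.
\end{proposition}

\begin{proof}
Put $m=n-3$ and $\vartheta=A_{kk}$. Let $C'$ be the leading $m\times m$ block of $C$, and write $d'=\det C'$ and $d=\det C$. Call $C$ \emph{admissible} if
\[ |d'|\geq N^{m-5},\qquad|d|\geq N^{k-5},\qquad(d,h)\leq N^5. \]
By Lemma \ref{lem3.3}, the other matrices contribute $O(N^{D-2})$.

Write $W_A(S)=e(A_C\cdot C)f(S)$, where $A_C$ is the leading block of $A$. By \eqref{eq7.1}, the partial derivatives of $f$ of order $l$ are $O((t/N)^l)$. For admissible $C$ with $|C|\ll N$, the region $|CY|\ll N$ has volume $O(N^{10})$ and lies in $|Y|\ll N^5$. We apply Proposition \ref{prop4.2} with $q=1$ and $L=N^{10}$, and obtain
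\begin{equation}\label{eq7.2}
\Sigma(A)=\sum_{C\text{ admissible}}e(A_C\cdot C)\sum_{|T|\ll N^6}r(C,T)\bar f(C,T)+O(N^{D-2}).
\end{equation}
Here $r(C,T)$ counts the $Y\in[0,1)^{k\times2}$ for which $S(C,Y,T)\in V(\Z)$.

\emph{A second bilinear form.} We decompose $C$ in turn as
\[ C=\begin{pmatrix}C'&C'y\\y^TC'&s+C'[y]\end{pmatrix},\qquad s=d/d'. \]
We may restrict to $|C'|\ll N$ and $N^{-4}\ll|s|\ll N^6$. For real $s$ in this range, regard $\bar f(C,T)$ as a function $F(C',y,s,T)$. It is supported on $|C'y|\ll N$, and the integral defining it is over a set of volume $O(N^{20})$ on which $|Y|\ll N^{10}$. Translating $y$ is the action of a unipotent subgroup which changes $Y$ by a map preserving volume. It follows that
\[ \partial_y^lF\ll_l N^{O(1)}t^l\qquad\text{and}\qquad\nabla_{s,T}F\ll N^{O(1)}. \]

By \eqref{eq4.1}, we have $\sum_Tr(C,T)\ll N^{k+O(1)}$ for each $C$ in question. The total weight of the terms with $|C'y|\ll N$ is therefore $\ll N^{D+O(1)}$. Divide the range of $(s,T)\in\R^4$ into cubes of side $N^{-c}$, where $c$ is a large absolute constant. In $F$, replace $(s,T)$ by a fixed point of its cube. This costs $O(N^{D-2})$. There are $N^{O(1)}$ cubes, so we fix one and write $F_{C'}(y)$ for the resulting function.

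Sort the matrices $C'$ by type, and choose isometries $\iota_{C'}:G_{C'}\to G$. We claim that, within a type, $r(C,T)$ depends only on $s$, $T$ and $x=\iota_{C'}(C'y)$. To see this, let $T^*$ be the $3\times3$ Schur complement of $C'$ in $S$. Modulo integer translations of $Y$, the matrix $S$ is specified by $T^*$ and two elements $x_1,x_2\in G$, subject to
\[ T^*\equiv-\Gram(x,x_1,x_2)\ (\mathrm{mod}\ 1),\qquad T^*_{11}=s,\qquad 0\leq T_{12}^*/s,\,T_{13}^*/s<1, \]
and to the conditions that $T$ is the Schur complement of $s$ in $T^*$ and $d's\det T=h$. This proves the claim.

The admissibility of $C$ depends only on $d'$ and $s$. Also $A_C\cdot C=\vartheta s+\vartheta C'[y]+\ell_{C'}(y)$, with $\ell_{C'}$ affine. The contribution of our cube to \eqref{eq7.2} is thus
\begin{equation}\label{eq7.3}
\ll N^{k+O(1)}\sum_{\text{types}}\sum_{x\in G}\Big|\sum_{C'}\Psi_{C'}(x)\Big|,
\end{equation}
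where
\[ \Psi_{C'}(x)=\sum_{\substack{y\in C'^{-1}\Z^m\\\iota_{C'}(C'y)=x}}F_{C'}(y)e\big(\vartheta C'[y]+\ell_{C'}(y)\big). \]

\emph{Gluing.} Let $C_1,C_2$ be two choices for $C'$ of the same type, and put $J=\diag(C_1,-C_2)$. The correlation $\sum_x\Psi_{C_1}(x)\overline{\Psi_{C_2}(x)}$ is a sum over the lattice
\[ \Lambda=\{(y_1,y_2):C_iy_i\in\Z^m,\ \iota_{C_1}(C_1y_1)=\iota_{C_2}(C_2y_2)\}, \]
which contains $\Z^{2m}$ with index $|d'|$. Since the $\iota_{C_i}$ are isometries, the bilinear form $J$ is integral on $\Lambda$. Comparing covolumes, we see that the Euclidean dual lattice is
\[ \Lambda^*=J\Lambda=\{(\kappa_1,-\kappa_2)\in\Z^{2m}:\iota_{C_1}(\kappa_1)=\iota_{C_2}(\kappa_2)\}. \]
The region $|Ju|\ll N$ has volume $O(N^{10})$, and it meets $O(N^{10})$ unit cubes because $|J|\ll N$. The correlation is therefore a combination, of total mass $N^{O(1)}$, of sums
\[ \Xi=\sum_{u\in\Lambda}U(u)e\big(\vartheta J[u]+\ell(u)\big). \]
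Here $\ell$ is affine, $U$ is supported in a ball of radius $O(1)$, and $\partial^lU\ll_l t^l$. Trivially $\Xi\ll|d'|$.

Call the pair $C_1,C_2$ \emph{bad} if $\Lambda^*$ contains a non-zero vector $(\kappa_1,-\kappa_2)$ of norm at most $Q$. To count bad pairs, we may assume by symmetry that $\kappa_1\neq0$. We have $C_1^{-1}[\kappa_1]\equiv C_2^{-1}[\kappa_2]\pmod1$ and $|C_1^{-1}|\ll N^4$. Given $C_2,\kappa_1,\kappa_2$, there are thus $N^{O(1)}$ possible values of $C_1^{-1}[\kappa_1]$. Apply Lemma \ref{lem3.4} to a primitive vector proportional to $\kappa_1$, and then Lemmas \ref{lem3.2} and \ref{lem3.3}. The number of bad pairs of each type is
\begin{equation}\label{eq7.4}
\ll t^{O(n)}N^{2\binom m2-m/2+O(1)}.
\end{equation}

\emph{Weyl differencing.} Suppose that the pair is not bad, and let $\mu_1,\dots,\mu_{2m}$ be the lengths of the vectors in a reduced basis of $\Lambda$. The transference theorem gives $\mu_i\ll1/Q$, and the identity $J\Lambda=\Lambda^*$ gives $\mu_i\gg Q/N$. Squaring and applying Poisson summation, we find that
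\[ |\Xi|^2\ll_l|d'|\sum_{v\in\Lambda,\ |v|\ll1}\ \sum_{v'\in\Lambda}\big(1+|J(v'-2\vartheta v)|/t\big)^{-l}. \]
The terms with $|J(v'-2\vartheta v)|>t^2$ are negligible. The region $|Jz|\leq t^2$ is covered by $O(N^{10})$ balls of radius $t^2/N$. For each ball, the integer coordinates of $v$ and $v'$ in the reduced basis satisfy
\[ v_i\ll1/\mu_i,\qquad v_i'-2\vartheta v_i-z_i\ll t^2/(N\mu_i), \]
for some fixed real numbers $z_i$.

By Dirichlet's theorem and our hypothesis, $2\vartheta$ lies within $r^{-2}$ of a reduced fraction whose denominator satisfies $Q<r\leq N/Q$. Splitting the range of $v_i$ into blocks of length $r$, we see that the number of pairs $(v_i,v_i')$ is
\[ \ll\Big(1+\frac1{r\mu_i}\Big)\Big(1+\frac{rt^2}{N\mu_i}\Big)=\frac1{\mu_i}\Big(\mu_i+\frac1r+\frac{rt^2}N+\frac{t^2}{N\mu_i}\Big)\ll\frac1{t\mu_i}. \]
As $\prod_i\mu_i\asymp1/|d'|$, we conclude that $\Xi\ll N^{O(1)}|d'|t^{-m}$.

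We now apply Cauchy's inequality to the sum over $x$ in \eqref{eq7.3}. There are $O(N^{m+\eps})$ types. Each contains $O(N^{\binom m2+\eps})$ matrices and has $|G|\ll N^m$. Since $D=\binom m2+3m+3$, the last bound and \eqref{eq7.4} give
\[ \Sigma(A)\ll N^{D-2}+N^{D+O(1)}\big(t^{-m/2}+t^{O(n)}N^{-m/4}\big). \]
This is $O(N^{D-2})$ by the choice of $\eta$ and $n_0$.
\end{proof}

We next pass from a single coefficient to the whole of $A$.

\begin{lemma}\label{lem7.2}
Suppose that \eqref{eq7.1} holds. Then either $\Sigma(A)\ll N^{D-2}$, or there are an integer $1\leq q\leq2Q^4$ and an integral $a$ such that $|A-a/q|\leq2Q/N$.
\end{lemma}

\begin{proof}
For each non-zero $v\in\{0,1\}^k$, a bounded change of the first $k$ basis vectors makes $A(v)$ the coefficient of $S_{kk}$. This preserves \eqref{eq7.1} and replaces $W$ by another fixed weight. By Proposition \ref{prop7.1}, we may assume that each $2A(v)$ lies within $Q/N$ of a rational number $\phi(v)$ with denominator at most $Q$. We take $\phi(0)=0$.

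A third difference of $\phi$ in three distinct coordinate directions has size at most $8Q/N$ and denominator at most $Q^8$, so it vanishes. Hence $\phi$ is a multilinear polynomial of degree at most $2$. In other words, $\phi(v)=2\tilde A(v)$ on the cube, for a rational $\tilde A$ with $|A_C-\tilde A|\leq2Q/N$.

Let $q'$ be the least common denominator of the entries of $2\tilde A$, and let $p\mid q'$. Then $q'\phi$ is a non-zero multilinear polynomial of degree at most $2$ modulo $p$, so it is non-zero on at least a quarter of the cube. At those points, the denominator of $\phi(v)$ contains the full power of $p$ dividing $q'$. Multiplying the denominators over the cube gives $q'\leq Q^4$. To finish, extend $\tilde A$ by zero and use \eqref{eq7.1}.
\end{proof}

\section{Proof of Theorem \ref{thm1.1} and Corollary \ref{cor1.2}}\label{sec8}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
Suppose first that $n\geq n_0$. Take $W\geq0$ equal to $1$ on $|S|\leq3$, and write
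\[ \mathcal E(f)=\sum_{S\in V(\Z)}f(S)-\int f\d\nu. \]
By \eqref{eq6.2} with $R=1$, moving an endpoint of a side $I_{ij}$ by $O(1)$ changes $\nu(\cB)$ by $O(N^{D-1+\eps})$. We may thus assume that all endpoints lie in $\Z+1/2$.

Fix a smooth $\varrho\geq0$ with integral $1$ and support in $[-1/2,1/2]$, and put $\varrho_H(x)=H^{-1}\varrho(x/H)$. With $\tau=t^{1/2}$, define
\[ \phi_{ij}=\mathbf 1_{I_{ij}}*\varrho_1,\qquad\phi_{ij}^0=\mathbf 1_{I_{ij}}*\varrho_{N/\tau},\qquad\phi_{ij}^1=\phi_{ij}-\phi_{ij}^0. \]
The function $\prod_{i\leq j}\phi_{ij}(S_{ij})$ agrees with $\mathbf 1_\cB$ at integer points, and its integral against $\nu$ is $\nu(\cB)+O(N^{D-1+\eps})$. We expand it into $O(1)$ products $f$, in which each factor is $\phi_{ij}^0$ or $\phi_{ij}^1$. We must show that $\mathcal E(f)\ll N^{D-1+\eps}$ for each of these. Put $R=\lceil2/\eta\rceil$.

Suppose that $f$ has at least $R$ factors $\phi_{ij}^1$. Each of them is supported within $N/\tau$ of the endpoints of $I_{ij}$. By \eqref{eq6.2}, the function $|f|$ has an $(N,\tau)$-smooth majorant with integral $\ll N^{D+\eps}\tau^{-R}\leq N^{D-1+\eps}$. Applying Theorem \ref{thm1.3} to this majorant gives the required bound.

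Otherwise, at least two indices occur in none of the factors $\phi_{ij}^1$. After a permutation, we may take these to be $n-1$ and $n$. Since $f(S)=W(S/N)f(S)$, Fourier inversion on $\Sym_n(\R)$ gives
\[ \mathcal E(f)=\int\hat f(A)\mathcal E(W_A)\d A,\qquad \hat f(A)\ll\prod_{i\leq j}\mathfrak m(A_{ij}),\qquad\mathfrak m(x)=\frac{\min\{N,|x|^{-1}\}}{1+|x|}. \]
Note that $\int\mathfrak m\ll\log N$ and $\mathcal E(W_A)\ll N^{D+\eps}$. The transform of $\phi_{ij}^0$ decays rapidly beyond $\tau/N$, so we may restrict the integral to frequencies satisfying \eqref{eq7.1}.

For $q\leq2Q^4$ and $a/q$ in lowest terms, let $\mathfrak M(q,a)=\{A:|A-a/q|\leq2Q/N\}$. On $\mathfrak M(1,0)$, Theorem \ref{thm1.3} gives $\mathcal E(W_A)\ll N^{D-2}$. Outside this set, Lemmas \ref{lem6.1} and \ref{lem6.2} give $\int W_A\d\nu\ll N^{D-2}$. If $A$ lies in none of the sets $\mathfrak M(q,a)$, then also $\Sigma(A)\ll N^{D-2}$, by Lemma \ref{lem7.2}.

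It remains to consider $A\in\mathfrak M(q,a)$ with $a\neq0$. Here Proposition \ref{prop5.1} and Lemmas \ref{lem6.1} and \ref{lem6.2} show that
\[ \Sigma(A)\ll N^{D-2}+N^{D+\eps}q^{-3}(1+N|A-a/q|)^{-2}. \]
Fix $q$ and a position $ij$, and consider the arcs with $a_{ij}\neq0$. They are disjoint, so integrating over the other coordinates of $A$ costs only a power of $\log N$. The second term above therefore contributes
\[ \ll N^{D+\eps}q^{-3}\sum_{a_{ij}\neq0}\frac{\mathfrak m(a_{ij}/q)}N\ll N^{D-1+\eps}q^{-2}. \]
Summing over $q$ and $ij$ proves the first assertion.

For the second assertion, let $n\geq6$ and $1\leq\tau\leq N$. We bound $\mathbf 1_\cB$ above and below by $(N,\tau)$-smooth functions which differ only within $N/\tau$ of the faces of $\cB$. By Theorem \ref{thm1.3} and \eqref{eq6.2}, the error is
\[ \ll N^{D+\eps}\big(\tau^{-1}+\tau^{O(n)}N^{-(n-5)/4}\big). \]
As $(n-5)/4\geq n/24$, it suffices to take $\tau$ to be a small absolute power of $N$.
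\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.2}]
The asymptotic formula follows from Theorem \ref{thm1.1} and Lemma \ref{lem6.3}. For integers $N$ we have $\cN(h,N+1/2)=\cN(h,N)$, whereas the main term increases by $\gg_hN^{D-1}$ between these two points. Hence the error term is not $o(N^{D-1})$.
\end{proof}

\end{document}
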